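\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The commutator width of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite group generated by $d$ elements and let $H$ be a normal subgroup of $G$. We show that every element of $[H,G]$ is a product of $d+1$ commutators $[h,g]$ with $h\in H$ and $g\in G$, and that $d$ commutators suffice if $G$ is soluble. Both numbers are best possible for every $d\geq2$. The earlier bounds, due to Nikolov and Segal and to Segal, were respectively cubic and quadratic in $d$. The same method proves a conjecture of Guralnick and Robinson: if $x\in G$ has prime order $p$ and every nontrivial commutator $[g,x]$ has order divisible by $p$, then $x\in O_p(G)$. For odd $p$ this holds for all $p$-elements.
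\end{abstract}

\maketitle

\section{Introduction}

Let $\al$ be an automorphism, or an element, of a finite group $G$. As in the work of Acciarri, Guralnick and Shumyatsky \cite{AGS}, we write $I_G(\al)$ for the set of commutators $[g,\al]=g^{-1}g^\al$ and $[G,\al]$ for the subgroup that they generate. It is shown in \cite{AGS} that for a coprime automorphism $\al$ the set $I_G(\al)$ controls the rank of $[G,\al]$, its solubility and the parity of its order. Here we make no coprimeness assumption, and we consider two basic questions about a set of commutators. How many of its elements are needed to express an element of the subgroup that it generates? What do their orders say about that subgroup?

It is classical that in a nilpotent group with $d$ generators every element of the derived subgroup is a product of $d$ commutators. For other finite groups even the existence of a bound is a deep fact. Segal \cite{Se} proved that $72d^2+46d$ commutators suffice in a finite soluble group with $d$ generators. Nikolov and Segal \cite{NS1} obtained the bound $12d^3+O(d^2)$ for all finite groups, and more generally for the subgroups $[H,G]$, in the course of their solution of Serre's problem on subgroups of finite index in profinite groups (see also \cite{NS2}). As far as we know, these have remained the best bounds. We determine the exact ones.

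\begin{theorem}\label{main}
Let $G$ be a finite group generated by $d$ elements and let $H$ be a normal subgroup of $G$. Every element of $[H,G]$ is a product of $d+1$ commutators $[h,g]$ with $h\in H$ and $g\in G$. If $G$ is soluble, then $d$ such commutators suffice.
\end{theorem}

The commutator width of a group is the least $k$ such that every element of its derived subgroup is a product of $k$ commutators. The next theorem shows that the extra commutator in the insoluble case is really needed. It is forced by the nonsplitting of the automorphism groups of extraspecial $2$-groups.

\begin{theorem}\label{main2}
For every $d\geq2$ there is a $d$-generator finite group of commutator width $d+1$, and there is a $d$-generator finite nilpotent group of commutator width $d$.
\end{theorem}

By compactness, the free profinite group of rank $d\geq2$ has commutator width exactly $d+1$, and the free prosoluble group of rank $d$ has commutator width exactly $d$. Applying Theorem \ref{main} to the terms of the lower central series, we find that every element of $\gamma_c(G)$ is a product of $(d+1)^{c-1}$ commutators $[g_1,\dots,g_c]$. In the setting of \cite{AGS}, where $\al$ is coprime and $H=[G,\al]$ is generated by $r$ elements, we have $H=[H,\al]$. So every element of $H$ is a product of $r+2$ elements of the sets $I_H(\beta)$ with $\beta\in H\langle\al\rangle$, whatever the order of $\al$.

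We turn to the second question. Guralnick and Robinson \cite{GR} proved that an element $x$ of prime order $p$ lies in $O_p(G)$ if $I_G(x)$ consists of $p$-elements. This was extended to all $p$-elements by Guralnick and Malle \cite{GM}, and further by Tong-Viet \cite{TV}. It was conjectured in \cite{GR}, and again in \cite{GTT}, that for $x$ of order $p$ it is enough to assume that the nontrivial elements of $I_G(x)$ have order \emph{divisible} by $p$. The conjecture was known when $O_p(G)$ is abelian \cite[Theorem 6.2]{GTT}, and almost simple groups are treated in \cite{TV} for elements of any order. The difficulty is that the hypothesis does not pass to $G/O_p(G)$. We prove the conjecture in a stronger form.

\begin{theorem}\label{main3}
Let $p$ be a prime and let $x$ be a $p$-element of a finite group $G$. If $p=2$, assume that $x^2=1$. If every nontrivial element of $I_G(x)$ has order divisible by $p$, then $x\in O_p(G)$.
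\end{theorem}

The restriction for $p=2$ cannot be omitted. As observed in \cite{GTT}, if $x$ has order $8$ in $\mathrm{GL}_2(3)$, then its nontrivial commutators have order $4$ or $6$.

All three theorems are proved by counting the lifts of a solution of a commutator equation from $G/N$ to $G$. When the solution generates $G/N$, only the $G$-invariant irreducible characters of $N$ contribute to the count. The plan of the proof of Theorem \ref{main}, in which a generating solution is lifted through a minimal normal subgroup of the form $N=[N,G]$, comes from \cite{Se} and \cite{NS1}. The gain comes from letting both entries of every commutator vary, since the number of lifts is then given by an exact formula. Theorem \ref{main3} and the insoluble case of Theorem \ref{main} use the classification of finite simple groups. The soluble case does not.

\section{Preliminary results}

Groups are finite unless they are said to be free or are built from a free group. Representations are complex and unitary. A \emph{tuple of genus $k$} is a sequence $t=(a_1,b_1,\dots,a_k,b_k)$ of elements of a group $G$, and we put
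$$w(t)=[a_1,b_1]\cdots[a_k,b_k].$$
If $N$ is a normal subgroup of $G$, then $tN$ denotes the set of the $|N|^{2k}$ tuples congruent to $t$ modulo $N$. Given a representation $\rho$ of $G$ and $x\in G$, we write
$$A_N(x)=\frac1{|N|}\sum_{u\in N}\rho(x^u).$$
The following observation applies in particular to $A_N(x)$.

\begin{lemma}\label{hom}
Let $T$ be a linear combination of the operators $\rho(y)$, $y\in xN$, which commutes with $\rho(N)$. Then $T$ leaves invariant each homogeneous component $W$ of $\rho|_N$, and $T$ annihilates $W$ unless $x$ stabilizes $W$.
\end{lemma}
\begin{proof}
We have $TW\subseteq W$ because $T$ commutes with $\rho(N)$, and $TW\subseteq\rho(x)W$ because $N$ stabilizes $W$.
\end{proof}

Let $\theta\in\Irr(N)$ be $G$-invariant and let $\Theta$ be a representation affording it. For each $g\in G$ there is a unitary matrix $P_g$, unique up to a scalar, such that $\Theta(u^g)=P_g^{-1}\Theta(u)P_g$ for all $u\in N$. The commutators $[P_a,P_b]$ do not depend on the scalars. For $N=G$ the next lemma is the formula of Frobenius, and for $z=1$ it is essentially a formula of Turaev \cite{Tur}.

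\begin{lemma}\label{count}
Suppose that the entries of $t=(a_1,b_1,\dots,a_k,b_k)$ generate $G$ modulo $N$, and let $z=w(t)n$ with $n\in N$. The number of $s\in tN$ with $w(s)=z$ is
$$|N|^{2k-1}\sum_\theta\varepsilon_\theta\,\theta(1)^{2-2k},$$
where $\theta$ runs over the $G$-invariant irreducible characters of $N$ and
$$\varepsilon_\theta=\theta(1)^{-1}\,\overline{\tr\big([P_{a_1},P_{b_1}]\cdots[P_{a_k},P_{b_k}]\Theta(n)\big)}.$$
In particular $|\varepsilon_\theta|\leq1$, and $\varepsilon_\theta=1$ for the trivial character.
\end{lemma}
\begin{proof}
Let $\rho$ be an irreducible representation of $G$, and let $T_i$ be the mean of $\rho([a,b])$ over $a\in a_iN$ and $b\in b_iN$. Put $T_\rho=T_1\cdots T_k$. By Fourier inversion, the proportion of $s\in tN$ with $w(s)=z$ is
\begin{equation}\label{fourier}
\frac1{|G|}\sum_\rho\dim\rho\cdot\tr\big(T_\rho\,\rho(z)^{-1}\big).
\end{equation}

Each $T_i$ commutes with $\rho(N)$. Suppose that $T_i$ is nonzero on a homogeneous component $W$ of $\rho|_N$. By Lemma \ref{hom}, $[a_i,b_i]$ stabilizes $W$. Since $T_i$ is the mean over $a$ of $\rho(a^{-1})A_N(a^{b_i})$, the element $a_i^{b_i}$ stabilizes $W$ too, and hence so does $a_i$. Since $T_i$ is also the mean over $b$ of $A_N((b^{-1})^{a_i})\rho(b)$, it maps $W$ into $\rho(b_i)W$. So $b_i$ stabilizes $W$. Thus, if $T_\rho\neq0$, some component is stabilized by all entries of $t$, and therefore by $G$. In this case $\rho|_N$ is a multiple of a $G$-invariant irreducible representation $\Theta$.

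For such $\rho$ we can write $\rho(gu)=P_g\Theta(u)\otimes Q_g$, where $g\in G$ and $u\in N$. By Schur's lemma, for any matrix $X$ the mean of $\Theta(u)^{-1}X\Theta(u)$ over $u\in N$ is the scalar $\tr(X)/\theta(1)$, and the mean of $\tr(X\Theta(u))\Theta(u)^{-1}$ is $X/\theta(1)$. Averaging first over $b$ and then over $a$, we get
$$T_i=\theta(1)^{-2}\cdot 1\otimes[Q_{a_i},Q_{b_i}].$$
It follows that $\tr(T_\rho\,\rho(z)^{-1})=\theta(1)^{-2k}\varepsilon_\theta\dim\rho$. The sum of $(\dim\rho)^2$ over all $\rho$ lying above $\theta$ is $|G:N|\theta(1)^2$. Substituting in \eqref{fourier} gives the formula.
\end{proof}

For quasisimple groups we need a crude but uniform estimate of the character degrees.

\begin{lemma}\label{zeta}
Let $L$ be the universal central extension of a nonabelian simple group $S$. Let $D$ be the least degree of a nontrivial irreducible character of $L$, and put $\eta=\sum_{1\neq\theta\in\Irr(L)}\theta(1)^{-2}$. Then $\eta\leq D^2/4$.
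\end{lemma}
\begin{proof}
It is sufficient that the number $k(L)$ of conjugacy classes be at most $D^4/4$.

Suppose that $S$ is of Lie type, is not the Tits group, and has no exceptional Schur multiplier. Then $L$ is the group of fixed points of a Steinberg endomorphism with parameter $q$ on a simply connected simple algebraic group of rank $r$. (For Suzuki and Ree groups the field has $q^2$ elements.) We have $k(L)\leq27.2\,q^r$ by \cite[Theorem 1.1]{FG}, and $D\geq(q^r-1)/2$ by the bounds of \cite{LS}. So $k(L)\leq27.2(2D+1)$, which is less than $D^4/4$ when $D\geq7$. If $D\leq6$, then $q^r\leq13$.

Next let $S=\mathrm{Alt}(n)$ with $n\geq14$. Write $f_\lambda$ for the degree of the character of a symmetric group labelled by a partition $\lambda$, and put $y_m=\sum_{\lambda\vdash m}f_\lambda^{-2}$. If $\lambda$ is not a rectangle, remove the last box of its last row to get $\mu$, and the last box of its last column to get $\nu$. The branching rule gives $f_\lambda\geq f_\mu+f_\nu$, whence $f_\lambda^{-2}\leq(f_\mu^{-2}+f_\nu^{-2})/8$. A partition of $m-1$ occurs at most twice as $\mu$ and at most twice as $\nu$. For $m\geq5$ the rectangles contribute at most $2+(m-2)/(m-1)^2<9/4$. Hence $y_m\leq y_{m-1}/2+9/4$. Since $y_4<9/2$, we get $y_n\leq9/2$. A nonlinear character of $\mathrm{Sym}(n)$ either stays irreducible on $S$ or splits in two halves, so the characters of $S$ contribute at most $8(y_n-2)\leq20$ to $\eta$. The faithful irreducible characters of $L$ number at most $k(S)\leq2^n$ and have degree at least $2^{\lfloor(n-2)/2\rfloor}$ \cite{Sch}. They contribute at most $8$. As $D=n-1$, we have $\eta\leq28<D^2/4$.

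There remain the sporadic groups, the Tits group, the alternating groups of degree at most $13$, and the groups of Lie type which have an exceptional multiplier or satisfy $q^r\leq13$. All of them are in \cite{Atlas}. When $D\geq7$, the bound $k(L)\leq|Z(L)|k(S)$ suffices. When $D\leq6$, one adds up the terms of $\eta$. The only close case is $L=\mathrm{SL}_2(5)$, where $D=2$ and $\eta=0.915$.
\end{proof}

Let $L$ be as above and suppose that $L$ is normal in a group $G$. We call a pair of elements of $G$ \emph{full} if the group of automorphisms of $S$ generated by the pair contains $\Inn(S)$.

\begin{lemma}\label{twisted}
Let $t$ be a tuple of genus $k\geq3$ in $G$ and let $z\in w(t)L$. There are at least $\frac15|L|^{2k-1}$ tuples $s\in tL$ such that $w(s)=z$ and the first two entries of $s$ form a full pair.
\end{lemma}
\begin{proof}
Write $t=(a_1,b_1,\dots,a_k,b_k)$, and let $X$ be the almost simple group induced on $S$ by $\langle a_1,b_1\rangle L$. Since $X/S$ is $2$-generated, so is $X$ \cite{DL}. By \cite[Theorem 1.1]{MQR}, at least $53/90$ of the pairs that generate $X$ modulo $S$ generate $X$. By Gasch\"utz's lemma \cite{Ga}, all generating pairs of $X/S$ have the same number of generating lifts. So at least $53/90$ of the pairs in $a_1L\times b_1L$ are full.

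Choose $s\in tL$ uniformly at random. For $y\in[a_1,b_1]L$, let $f_1(y)/|L|$ be the probability that the first commutator in $w(s)$ equals $y$. Let $f_0(y)/|L|$ be the probability that moreover the first pair is full, and let $f_2(y)/|L|$ be the probability that the product of the other $k-1$ commutators equals $y^{-1}z$. We must show that the mean of $f_0f_2$ is at least $1/5$.

Write $\|f\|^2$ for the mean of $f^2$. Then $\|f_1\|^2/|L|$ is the probability that two independent copies of the first commutator coincide. This is an equation of genus $2$, so Lemma \ref{count}, applied in $\langle a_1,b_1\rangle L$, gives $\|f_1\|^2\leq1+\eta$. In the same way, an equation of genus $2k-2\geq4$ gives
$$\|f_2-1\|^2=\|f_2\|^2-1\leq\sum_{\theta\neq1}\theta(1)^{-6}\leq\eta/D^4.$$
Since $0\leq f_0\leq f_1$, the Cauchy--Schwarz inequality and Lemma \ref{zeta} show that the mean of $f_0f_2$ is at least
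$$\frac{53}{90}-\sqrt{\frac{1+\eta}{D^2}\cdot\frac{\eta}{D^2}}\ \geq\ \frac{53}{90}-\sqrt{\frac12\cdot\frac14}\ >\ \frac15.$$
This proves the lemma.
\end{proof}

We will also use the following consequence of a theorem of Dade and Turull \cite{Da,Tu}.

\begin{theorem}\label{dade}
Let $r$ be a prime, $E$ a normal $r'$-subgroup of a group $X$, and $R$ an $r$-subgroup such that $ER$ is normal in $X$. An $X$-invariant character $\theta\in\Irr(E)$ extends to $X$ if and only if its Glauberman correspondent in $\Irr(C_E(R))$ extends to $N_X(R)$.
\end{theorem}

\section{Theorems \ref{main2} and \ref{main3}}

We start with the lower bounds in Theorem \ref{main2}; the matching upper bounds are given by Theorem \ref{main}. The first lemma allows us to consider only tuples whose entries generate the group. We call these \emph{generating tuples}.

\begin{lemma}\label{force}
Let $d\geq2$, let $p$ be a prime, let $G_0$ be a $d$-generator group and let $z_0\in G_0'$. Suppose that no generating tuple $t$ of genus $k$ in $G_0$ satisfies $w(t)=z_0$. Then some $d$-generator extension of an abelian $p$-group by $G_0$ has commutator width greater than $k$.
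\end{lemma}
\begin{proof}
Write $G_0=F/R$ with $F$ free of rank $d$, and let $y\in F'$ be a preimage of $z_0$. If $R\leq M<F$, then $M/M'$ is free abelian of rank greater than $d$, and the image of $R$ in it has finite index. Since $R/(R\cap F')$ has rank $d$, the image of $R\cap F'$ in $M/M'$ is infinite. So the set of $u\in R\cap F'$ with $yu\in M'$ is empty or a coset of a subgroup of infinite index. By B.~H.~Neumann's lemma, finitely many such cosets do not cover $R\cap F'$. Hence $z_0$ has a preimage $z\in F'$ lying in none of the subgroups $M'$. Choose a power $e$ of $p$ such that $z$ lies in none of the subgroups $M'M^e$, and put $G=F/R'R^e$.

Suppose that the image of $z$ in $G$ equals $w(t)$ for a tuple $t$ of genus $k$. By hypothesis the image of $t$ in $G_0$ generates a proper subgroup $M/R$. Then $z\in M'R'R^e\leq M'M^e$, a contradiction.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{main2}]
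First let $p$ be odd and let $G_0$ be the largest $d$-generator group of class $2$ and exponent $p$. A generating tuple of genus $k$ with $w(t)=1$ gives vectors $a_i,b_i$ which span $\mathbb F_p^d$ and satisfy $\sum a_i\wedge b_i=0$. Evaluation on these vectors embeds the dual of $\mathbb F_p^d$ as a totally isotropic subspace of the symplectic space $\mathbb F_p^{2k}$. So $k\geq d$, and Lemma \ref{force} yields a $d$-generator $p$-group of commutator width at least $d$.

Now let $E$ be the extraspecial group $2^{1+8}_+$ in its real irreducible representation of degree $16$. Let $\theta$ be the character of this representation, and put $V=E/\{\pm1\}$. Let $C$ be the normalizer of $E$ in the real orthogonal group. Every automorphism of $E$ fixes $\theta$, so $C/\{\pm1\}=\Aut(E)$. The group $C/E=\Out(E)$ is the full orthogonal group of $V$. It is irreducible on $V$ and is $2$-generated \cite{DL}. By a theorem of Griess \cite{Gr}, $\Aut(E)$ does not split over $V=\Inn(E)$.

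Fix $d$ generators of $C/E$, and let $\mathcal T$ be the set of all their lifts $\tau=(\tau_1,\dots,\tau_d)$ to $C$. Let $G_0\leq C^{\mathcal T}$ be generated by the $d$ elements $(\tau_i)_{\tau\in\mathcal T}$. Let $z_0\in C^{\mathcal T}$ be the element all of whose coordinates are $-1$.

We claim that $z_0\in G_0'$. Let $\Gamma$ be the group of those elements of $\Aut(E)^{\mathcal T}$ whose coordinates agree modulo $V$, and let $\bar G_0$ be the image of $G_0$ in $\Gamma$. Suppose that $\bar G_0$ does not contain the diagonal copy $V_0$ of $V$. The $\Out(E)$-module $V^{\mathcal T}$ is semisimple and $V_0$ is irreducible, so $V_0$ has a complement $U$ in $V^{\mathcal T}$ containing $\bar G_0\cap V^{\mathcal T}$. Then $\Gamma/U$ is isomorphic to the diagonal copy of $\Aut(E)$, and the image of $\bar G_0$ in it is a complement to $V_0$. This contradicts Griess's theorem. So $G_0$ contains each diagonal element of $E^{\mathcal T}$ up to signs, and $z_0$ is the commutator of two such elements.

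In view of Lemma \ref{force}, it remains to rule out a generating tuple $t$ of genus $d$ in $G_0$ with $w(t)=z_0$. The projections $t_\tau$ of such a tuple to $C$ satisfy $w(t_\tau)=-1$, generate $C$ modulo $E$, and are all congruent modulo $E$. Fix one of them, say $t'$, and identify $t'E$ modulo signs with $V^{2d}$. The value $w(s)$ does not depend on signs. Let $X\subseteq V^{2d}$ be the set where $w(s)=\pm1$. The only $C$-invariant irreducible characters of $E$ are $1$ and $\theta$, and for $\theta$ we may take $P_g=g$. So by Lemma \ref{count} the equation $w(s)=\pm1$ has $|E|^{2d-1}(1\pm|V|^{1-d})$ solutions in $t'E$. Therefore
\begin{equation}\label{gauss}
\sum_{s\in X}w(s)=|V|^d.
\end{equation}

We can write $E$ as $V\times\mathbb F_2$ in such a way that multiplication, inversion and all automorphisms are linear in the first coordinate and of degree at most $2$ in the second. It follows that $X$ is an affine subspace of $V^{2d}$ and that $w=(-1)^f$ on $X$, where $f$ is a polynomial of degree at most $2$. The entries of $t$ are words in the generators of $G_0$, and conversely. So $\tau\mapsto t_\tau$ induces an injective affine map $V^d\to X$. Its image $Y$ has $|V|^d$ points, and $w=-1$ on $Y$.

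Let $X_0$ and $Y_0$ be the vector spaces parallel to $X$ and $Y$, and let $B$ be the bilinear form on $X_0$ associated with $f$. Fix $y\in Y$. Since $f$ is constant on $Y$, we have
$$f(y+v+u)=f(y+v)+B(v,u)\qquad(v\in X_0,\ u\in Y_0).$$
Thus $Y_0\leq Y_0^\perp$, and the sum of $w$ over $Y+v$ is $\pm|V|^d$ if $v\in Y_0^\perp$ and is $0$ otherwise. By \eqref{gauss} the index $|Y_0^\perp:Y_0|$ is odd, so it equals $1$. But then the sum in \eqref{gauss} is the sum over $Y$, which is $-|V|^d$. This contradiction completes the proof.
\end{proof}

We now prepare for Theorem \ref{main3}. The main step is the following proposition. It says that, under a generation hypothesis, the only obstruction to lifting a product of conjugates through a normal subgroup of odd order is the central one. Central obstructions of this kind are familiar from the theory of modular towers \cite{Fr}. The last paragraph of the proof uses an idea from Isaacs's treatment of fully ramified sections of odd order \cite{Is}.

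\begin{proposition}\label{lift}
Let $N$ be a normal subgroup of odd order of a group $G$, and let $x_1,\dots,x_k\in G$. Suppose that $G=\langle x_1^{u_1},\dots,x_k^{u_k}\rangle$ for all $u_1,\dots,u_k\in N$. As the $u_i$ run over $N$, the product $x_1^{u_1}\cdots x_k^{u_k}$ is uniformly distributed on the coset $x_1\cdots x_k[N,G]$.
\end{proposition}
\begin{proof}
We compare the Fourier transforms of the two distributions at an irreducible representation $\rho$ of $G$. If $\rho$ is trivial on $[N,G]$, both are equal to $\rho(x_1\cdots x_k)$. Otherwise the uniform distribution has transform $0$, and we must show that $A_N(x_1)\cdots A_N(x_k)=0$. Suppose not. Passing to a quotient, we may assume that $\rho$ is faithful. Then $N$ is not central.

Let $M\leq N$ be normal in $G$. The operator $A_N(x_i)$ is the mean of the $A_M(y)$ over $y\in x_i^N$. So there are $y_i\in x_i^N$ with
\begin{equation}\label{nonzero}
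A_M(y_1)\cdots A_M(y_k)\neq0.
\end{equation}
The $y_i$ generate $G$, so Lemma \ref{hom} shows that $\rho|_M$ is homogeneous. In particular, every abelian normal subgroup of $G$ contained in $N$ is central and cyclic.

Choose $E\leq N$ minimal among the noncentral normal subgroups of $G$. Since $N$ is soluble, $E'$ is central. So $E$ is a $p$-group of class $2$ for an odd prime $p$, its centre $Z$ is cyclic and central in $G$, and $E/Z$ is a chief factor of $G$. This factor is not cyclic, hence not central, and so $E=[E,G]$. The map $e\mapsto e^p$ is a $G$-homomorphism from $E$ to $Z$ and is therefore trivial. Thus $E$ is extraspecial of exponent $p$.

The operation $e+f=ef[f,e]^{(p+1)/2}$ makes $E$ a vector space over $\mathbb F_p$ on which $G$ acts linearly. Let $\Omega$ be the set of linear maps $E\to Z$ that are the identity on $Z$. We have $|\Omega|=|E:Z|>1$. Since $f^e=f+[f,e]$, the stabilizer in $E$ of any point of $\Omega$ is $Z$. So $E$ is transitive on $\Omega$. If $y\in G$ has no fixed point on $\Omega$, then $Z$ lies in the image of the linear map $y-1$. In this case $y^e=yz$ for some $e\in E$ and $1\neq z\in Z$. Hence $A_E(y)=\rho(z)A_E(y)$, which forces $A_E(y)=0$. Taking $M=E$ in \eqref{nonzero}, we conclude that each $y_i$ fixes a point of $\Omega$. Suitable $E$-conjugates of the $y_i$ then fix the same point. They generate $G$, which contradicts the transitivity of $E$.
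\end{proof}

For simple groups the next lemma is due to Tong-Viet. We adapt his argument to covering groups.

\begin{lemma}\label{quasi}
Let $p$ be an odd prime, $L$ a quasisimple group whose centre $Z$ is a $p$-group, and $\al\neq1$ an automorphism of $L$ of $p$-power order. Then $I_L(\al)$ contains a nontrivial $p'$-element.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.2]{TV}, every nontrivial element of an almost simple group has a commutator which is a nontrivial $p'$-element. So we may assume that $Z\neq1$. Then either $S=L/Z$ is of Lie type (we regard $\mathrm{Alt}(6)$ as $\mathrm{PSL}_2(9)$), or $p=3$ and $S$ is sporadic or $\mathrm{Alt}(7)$ \cite[Section 6.1]{GLS}. Suppose that the lemma fails.

Let $\theta$ be a character of $p$-defect zero of $S$, if there is one. For $\lambda\in\Irr(Z)$ put $\theta_\lambda(g)=\lambda(g_p)\theta(gZ)$ if the $p$-part $g_p$ of $g$ lies in $Z$, and $\theta_\lambda(g)=0$ otherwise. These are irreducible characters of $L$ \cite[Theorem 9.12]{Na}, and their sum vanishes on all elements of order divisible by $p$. For $\chi\in\Irr(L)$, the mean of $\chi(g^{-1}g^\al)$ over $g\in L$ is $0$ unless $\chi$ is $\al$-invariant. In that case it is $|\hat\chi(\al)|^2/\chi(1)$, where $\hat\chi$ is an extension of $\chi$ to the semidirect product $L\langle\al\rangle$. Summing over $\lambda$ we obtain
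\begin{equation}\label{defect}
\frac{|Z|\,\theta(1)^2}{|L:C_L(\al)|}=\sum|\hat\theta_\lambda(\al)|^2,
\end{equation}
where the sum is over the $\al$-invariant characters $\theta_\lambda$. The right side is an algebraic integer, so $|L:C_L(\al)|$ divides $|Z|\theta(1)^2$.

If $S$ is of Lie type in characteristic $p$, take the Steinberg character for $\theta$. Then $C_L(\al)$ has $p$-power index. So all conjugates of $\al$ lie in one Sylow $p$-subgroup of $L\langle\al\rangle$, which is impossible since $[L,\al]=L$. If $S$ is of Lie type in characteristic $\ell\neq p$, then $\theta$ can be chosen of degree prime to $\ell$ \cite[Lemma 2.3]{TV}. Thus $\al$ centralizes a Sylow $\ell$-subgroup of $S$. No nontrivial $\ell'$-automorphism of $S$ does so \cite[Lemma 2.4]{TV}.

In the remaining cases $p=3$ and $\al$ is induced by a noncentral $3$-element $h\in L$. Then the right side of \eqref{defect} would be zero, so $S$ has no character of $3$-defect zero. By \cite[Corollary 2]{GO}, and because $Z\neq1$, the group $S$ is $\mathrm{Alt}(7)$ or $\mathrm{Suz}$. Every element of order $3$ in $\mathrm{Alt}(7)$ lies in a subgroup $\mathrm{Alt}(4)$. So in the first case $h$ normalizes a $2$-subgroup of $L$ without centralizing it, a contradiction.

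Finally, let $S=\mathrm{Suz}$. A Sylow $3$-subgroup containing $hZ$ lies in a quasisimple subgroup $J=3{\cdot}\mathrm{PSU}_4(3)$, and also in a maximal subgroup $3^5{:}M_{11}$ which does not normalize $Z(J)$ \cite{Atlas}. The subgroup $3^5$ contains $Z(J)$ and is contained in $J$. So after conjugating $h$ we may assume that $hZ\in J\setminus Z(J)$. Then $h$ acts nontrivially on the derived subgroup of the preimage of $J$ in $L$. This is a quasisimple group of Lie type in characteristic $3$ whose centre is a $3$-group, a case that we have already excluded.
\end{proof}

\begin{lemma}\label{central}
Let $p$ be an odd prime and suppose that $O_p(G)\leq Z(G)$. If $x$ is a $p$-element of $G$ outside $O_p(G)$, then $I_G(x)$ contains a nontrivial $p'$-element.
\end{lemma}
\begin{proof}
We may assume that $x$ centralizes $O_{p'}(G)$, and hence the Fitting subgroup. The generalized Fitting subgroup contains its own centralizer, so some component $L$ of $G$ is not centralized by $x$. If $L^x\neq L$, take a noncentral $p'$-element $g\in L$. Then $g^{-1}g^x$ is a nontrivial $p'$-element. If $L^x=L$, apply Lemma \ref{quasi} to $L/O_{p'}(L)$.
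\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By the Baer--Suzuki theorem, an involution $x$ outside $O_2(G)$ inverts an element $g\neq1$ of odd order, and then $[g,x]=g^{-2}$. So let $p$ be odd and let $G$ be a counterexample of least order. Put $N=O_p(G)$. Lemma \ref{central} applies to $G/[N,G]$. It gives a conjugate $y$ of $x$ such that $y^{-1}x$ is a nontrivial $p'$-element modulo $[N,G]$, and hence also modulo $N$.

Let $u,v\in N$. The subgroup $K=\langle y^u,x^v\rangle$ is not a $p$-group. Both of its generators satisfy the hypothesis of the theorem in $K$, so if $K$ were proper they would both lie in $O_p(K)$. Hence $K=G$. By Proposition \ref{lift}, every element of the coset $y^{-1}x[N,G]$ has the form $(y^{-1})^ux^v$, and is therefore conjugate to an element of $I_G(x)$. This coset contains the $p'$-part of $y^{-1}x$, which is nontrivial. We have reached a contradiction.
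\end{proof}\section{Proof of Theorem \ref{main}}

There is nothing to prove if $d=1$. Throughout this section $G$ is generated by $d\geq2$ elements, $H$ is a normal subgroup of $G$, and either $k=d+1$, or $k=d$ and $G$ is soluble. We prove the following statement by induction on $|G|$.

\begin{proposition}\label{gen}
For every $z\in[H,G]$ there is a generating tuple $t=(h_1,g_1,\dots,h_k,g_k)$ in $G$ such that $h_1,\dots,h_k\in H$ and $w(t)=z$.
\end{proposition}

\subsection{The hypercentral case}

The next lemma is well known. It proves the proposition when $H$ lies in the hypercentre $Z_\infty(G)$, since we may add a trivial pair if $k=d+1$.

\begin{lemma}\label{nil}
Suppose that $H\leq Z_\infty(G)$ and $G=\langle g_1,\dots,g_d\rangle$. Then every $z\in[H,G]$ has the form $[h_1,g_1]\cdots[h_d,g_d]$ with $h_i\in H$.
\end{lemma}
\begin{proof}
We may assume that $[H,G]\neq1$. Let $A$ and $B=[A,G]$ be the last two nontrivial terms of the series $H,[H,G],[H,G,G],\dots$. By induction $z=b\prod[h_i,g_i]$ with $b\in B$. Since $B$ is central, the commutator map $A\times G\to B$ is bilinear. So $b=\prod[a_i,g_i]$ for some $a_i\in A$, and $z=\prod[a_ih_i,g_i]$.
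\end{proof}

From now on we assume that $H\not\leq Z_\infty(G)$. Then $H$ contains a normal subgroup $N\neq1$ of $G$ with $N=[N,G]$. Choose a minimal one, and put $Z=N\cap Z_\infty(G)$ and $V=N/Z$. Let $\mathcal M$ be the set of maximal subgroups $M$ of $G$ with $MN=G$.

\begin{lemma}\label{qmn}
\begin{itemize}
\item[(i)] $V$ is a noncentral chief factor of $G$, and $Z\leq Z(N)$.
\item[(ii)] Every $M\in\mathcal M$ contains $Z$.
\item[(iii)] Fewer than $|V|^d$ subgroups $M\in\mathcal M$ satisfy $M\cap N=Z$.
\end{itemize}
\end{lemma}
\begin{proof}
By minimality, every normal subgroup of $G$ properly contained in $N$ is hypercentral, while $N$ is not. Moreover $N$ lies in every term of the lower central series of $G$, so it centralizes $Z_\infty(G)$. This gives (i). A maximal subgroup not containing $Z_\infty(G)$ is normal, so it contains $G'\geq N$. This gives (ii). For (iii), fix generators $g_1,\dots,g_d$ of $G$. A complement $M/Z$ to $V$ contains exactly one element of each coset $g_iN/Z$, and it is generated by these elements. Of the $|V|^d$ possible choices, $(g_1Z,\dots,g_dZ)$ does not occur.
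\end{proof}

By induction there is a tuple $t=(h_1,g_1,\dots,h_k,g_k)$ with $h_i\in H$ which generates $G$ modulo $N$ and satisfies $z\in w(t)N$. By a \emph{solution} we mean a tuple $s\in tN$ with $w(s)=z$. Since $N\leq H$, it suffices to find a solution that lies in no member of $\mathcal M$.

\subsection{The soluble case}

Here we assume that $V$ is an abelian $p$-group, as is always the case if $G$ is soluble. Then $N$ is nilpotent, and by minimality it is a $p$-group. The members of $\mathcal M$ are precisely the preimages of the complements to $V$ in $G/Z$.

Let $q$ be the order of the field $\operatorname{End}_G(V)$, so that $q\leq|V|$, and put $V^*=\Irr(V)$. Let $\Lambda$ be the group of $G$-invariant linear characters of $Z$, and let $\Lambda_0$ be the subgroup of those that are trivial on $N'$.

\begin{lemma}\label{lambda}
\begin{itemize}
\item[(i)] $|\Lambda_0|\leq|H^1(G/N,V^*)|\leq|V|^{d-1}$.
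\item[(ii)] $|\Lambda:\Lambda_0|\leq q$, and $\Lambda=\Lambda_0$ unless $V\cong V^*$ as $G$-modules.
\item[(iii)] There is exactly one irreducible character of $N$ above each $\lambda\in\Lambda\setminus\Lambda_0$, and its degree is $|V|^{1/2}$. These are all the nontrivial $G$-invariant irreducible characters of $N$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the exact sequence of $G/N$-modules
$$1\to V^*\to\Irr(N/N')\to\Irr(Z/N')\to1.$$
The middle term has no nontrivial fixed points because $N=[N,G]$. So $\Lambda_0$ embeds in $H^1(G/N,V^*)$. There are at most $|V|^d$ cocycles and exactly $|V|$ coboundaries, whence (i).

For $\lambda\in\Lambda$ the rule $(x,y)\mapsto\lambda([x,y])$ defines a $G$-invariant bilinear form on $V$. We obtain a homomorphism $\Lambda\to\Hom_G(V,V^*)$ with kernel $\Lambda_0$, whence (ii). If $\lambda\notin\Lambda_0$, the form is nondegenerate, and so $\lambda$ is fully ramified in $N$. On the other hand, a nontrivial $G$-invariant irreducible character of $N$ is nonlinear, so it lies above a member of $\Lambda\setminus\Lambda_0$. This proves (iii).
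\end{proof}

Let $\xi|N|^{2k-1}$ be the number of all solutions, and let $\xi'|N|^{2k-1}$ be the number of solutions lying in some member of $\mathcal M$. For $M\in\mathcal M$, the tuples in $tN$ that lie in $M$ form a set $t'Z$, where $t'$ generates $M$ modulo $Z$. The $M$-invariant characters of $Z$ are the members of $\Lambda$. So by Lemma \ref{count} there are at most $|Z|^{2k-1}|\Lambda|$ solutions in $M$. Applying the same lemma to $G$ and $N$, we arrive at
\begin{equation}\label{ineq}
\xi\geq1-|\Lambda\setminus\Lambda_0|\,|V|^{1-k}\qquad\text{and}\qquad\xi'\leq|\mathcal M|\,|\Lambda|\,|V|^{1-2k}.
\end{equation}
We need $\xi>\xi'$. If $k=d+1$, then Lemmas \ref{qmn} and \ref{lambda} give
$$\xi\geq1-\frac{q-1}{|V|}\geq\frac1{|V|}\geq\frac q{|V|^2}>\xi'.$$

So let $G$ be soluble and $k=d$. If $\Lambda=\Lambda_0$, the same lemmas give $\xi\geq1>\xi'$. Otherwise fix $\lambda\in\Lambda\setminus\Lambda_0$ and let $\theta$ be the irreducible character of $N$ above it. Then $\theta$ is a faithful character of $E=N/\ker\lambda$, and $Z(E)=Z/\ker\lambda$ is cyclic. Put $C=C_G(E)$. There are $|V|$ automorphisms of $E$ acting trivially on both $V$ and $Z(E)$, so all of them are inner. Hence $C_G(V)=NC$, and $NC/C\cong V$ is a self-centralizing minimal normal subgroup of the soluble group $G/C$. It therefore has a complement $A=M_0/C$, and $M_0\in\mathcal M$.

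It follows that $|\mathcal M|=|V|\,|H^1(G/N,V)|$. This is a power of $q$ which is less than $|V|^d$, so $|\mathcal M|\leq|V|^d/q$. Since $V\cong V^*$, we get $|\Lambda_0|\leq|V|^{d-1}/q$ and $|\Lambda|\leq|V|^{d-1}$. Now \eqref{ineq} yields
$$\xi\geq1/q\geq\xi',$$
and it suffices to show that one of the two inequalities in \eqref{ineq} is strict. The second one is strict if $M_0$ contains no solution. So we may replace $t$ by a solution lying in $M_0$, and it is enough to show that $\varepsilon_\theta\neq-1$ in Lemma \ref{count}.

Let $R$ be a minimal normal subgroup of $A$. As $A$ is faithful and irreducible on $V$, the subgroup $R$ is an $r$-group for a prime $r\neq p$, and $C_E(R)=Z(E)$. The normalizer of $R$ in the semidirect product $EA$ is $Z(E)\times A$, and every linear character of $Z(E)$ extends to it. By Theorem \ref{dade}, $\theta$ extends to $EA$. Thus the matrices $P_g$ for $g\in M_0$ can be chosen to form a representation of $M_0$ which is trivial on $C$. With this choice $\varepsilon_\theta=\overline{\tr P_z}/\theta(1)$. If $\varepsilon_\theta=-1$, then $P_z=-1$. But a scalar $P_z$ means that $z$ centralizes $E$, so that $z\in C$ and $P_z=1$. Hence $\varepsilon_\theta\neq-1$, as required.

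\subsection{The general case}

It remains to consider the case where $V=S_1\times\dots\times S_n$ is a product of copies of a nonabelian simple group $S$. Here $k=d+1\geq3$. By minimality $N$ is perfect, so it is a quotient of its universal central extension $\tilde N=L_1\times\dots\times L_n$, where $L_i$ is the universal central extension of $S_i$. We call a tuple in $tN$ \emph{good} if, in the subgroup generated by its entries, the normalizer of $S_1$ induces all inner automorphisms of $S_1$.

\begin{lemma}\label{good}
There are at least $\frac15|N|^{2k-1}$ good solutions.
\end{lemma}
\begin{proof}
We reduce to Lemma \ref{twisted} by passing to a covering surface. Let $F$ be the free group on $x_1,y_1,\dots,x_k,y_k$ and put $c=\prod[x_i,y_i]$. The tuple $t$ defines a homomorphism $F\to G$. So $F$ acts on $\tilde N$, permuting the $L_i$ transitively, and we have a homomorphism $\tilde N\rtimes F\to G$. A \emph{section} is a homomorphism $\sigma:F\to\tilde N\rtimes F$ with $\sigma(f)\in f\tilde N$ for all $f$. A uniformly random section sends the free generators to a tuple whose image in $G$ is uniformly distributed on $tN$. Call $\sigma$ good if this image is good. The element $z$ has $|\tilde N|/|N|$ preimages in $c\tilde N$. So it suffices to show that, for each $\omega\in c\tilde N$, a random section is good and satisfies $\sigma(c)=\omega$ with probability at least $1/(5|\tilde N|)$. Conjugation by $\tilde N$ permutes the good sections. Hence it is equivalent to show that
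\begin{equation}\label{goal}
\Pr\big(\sigma\text{ is good and }\sigma(c)\in\omega^{\tilde N}\big)\geq\frac15\cdot\frac{|\omega^{\tilde N}|}{|\tilde N|}.
\end{equation}

Let $F_1$ be the normalizer of $L_1$ in $F$, a subgroup of index $n$. Let $\pi:\tilde N\rtimes F_1\to L_1\rtimes F_1$ be the quotient map by $L_2\times\dots\times L_n$, and put $\sigma_1=\pi\circ\sigma|_{F_1}$. Whether $\sigma$ is good depends only on $\sigma_1$. Moreover, $\sigma_1$ is uniformly distributed among the sections $F_1\to L_1\rtimes F_1$. To see this, note that the $2kn$ coordinates of $\sigma$ correspond to the edges of the Schreier graph of $F$ on $\{L_1,\dots,L_n\}$. For $f\in F_1$, the element $f^{-1}\sigma_1(f)$ is a product of fixed isomorphic images of these coordinates and their inverses, taken along the closed path traced by $f$. Each member of a Schreier basis of $F_1$ crosses exactly one edge outside the spanning tree, exactly once, and distinct members cross distinct edges. So the values of $\sigma_1$ on this basis are uniform and independent.

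The group $F$ is the fundamental group of a compact orientable surface of genus $k$ with one boundary curve $c$, and $F_1$ corresponds to a connected covering of degree $n$. Suppose that $c$ has $b$ cycles on $\{L_1,\dots,L_n\}$, of lengths $n_1,\dots,n_b$. Then the covering surface has $b$ boundary curves, and
$$F_1=\Big\langle \al_1,\beta_1,\dots,\al_\gamma,\beta_\gamma,c_1,\dots,c_b\ \Big|\ \prod_{i=1}^\gamma[\al_i,\beta_i]=c_1\cdots c_b\Big\rangle.$$
Here $c_j=f_jc^{n_j}f_j^{-1}$ for some $f_j\in F$ such that $L_1^{f_j}$ lies in the $j$th cycle. Comparing Euler characteristics gives $2\gamma+b-2=n(2k-1)$. Since $b\leq n$, we have $\gamma\geq k\geq3$.

For $y\in c\tilde N$ put $\nu_j(y)=\pi(f_jy^{n_j}f_j^{-1})\in c_jL_1$. These are the cycle products of $y$. As in any wreath product, the map $(\nu_1,\dots,\nu_b)$ from $c\tilde N$ to $c_1L_1\times\dots\times c_bL_1$ is onto with fibres of equal size, and two elements of $c\tilde N$ are $\tilde N$-conjugate if and only if their $j$th cycle products are $L_1$-conjugate for every $j$. Let $C_j$ be the $L_1$-class of $\nu_j(\omega)$. Then
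$$\frac{|\omega^{\tilde N}|}{|\tilde N|}=\prod_{j=1}^b\frac{|C_j|}{|L_1|}.$$
Furthermore $\sigma_1(c_j)$ is $L_1$-conjugate to $\nu_j(\sigma(c))$. So $\sigma(c)\in\omega^{\tilde N}$ if and only if $\sigma_1(c_j)\in C_j$ for all $j$.

There are $|L_1|^{2\gamma+b-1}$ sections $\sigma_1$. Prescribe the values $\sigma_1(c_j)\in C_j$ arbitrarily, and apply Lemma \ref{twisted} in the finite group obtained from $L_1\rtimes F_1$ by replacing $F_1$ with its image in $\Aut(L_1)$. It gives at least $\frac15|L_1|^{2\gamma-1}$ ways to complete these values to a section for which $\sigma_1(\al_1),\sigma_1(\beta_1)$ is a full pair. Every $\sigma$ inducing such a section is good, and \eqref{goal} follows.
\end{proof}

\begin{lemma}\label{bad}
Fewer than $\frac15|N|^{2k-1}$ good tuples lie in members of $\mathcal M$.
\end{lemma}
\begin{proof}
We use two consequences of the classification. The group $S$ is $2$-generated, so $|\Aut(S)|\leq|S|^2$. Its Schur multiplier has order at most $|S|^{1/2}$ \cite[Section 6.1]{GLS}, so $|Z|\leq|S|^{n/2}$.

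Suppose that $M\in\mathcal M$ contains a good tuple. Put $K=M\cap N$ and $m=|N:K|$. The number of tuples in $tN$ that lie in $M$ is $|K|^{2k}=|K|m^{1-2k}|N|^{2k-1}$. So we must bound the sum of $|K|m^{1-2k}$ over all such $M$. The projection of $K/Z$ to $S_1$ is normal in $S_1$, and $M$ permutes the $S_i$ transitively. Hence either $K=Z$ or $K/Z$ is a proper subdirect product of the $S_i$.

By Lemma \ref{qmn}(iii), the subgroups with $K=Z$ contribute at most
$$|V|^d\,|Z|\,|V|^{-2d-1}\leq|V|^{-2}\leq1/3600.$$

In the other case $n\geq2$, and $K/Z$ is a product of full diagonal subgroups over the blocks of a $G$-invariant partition of $\{S_1,\dots,S_n\}$. Let $l\geq2$ be the size of the blocks. Then $m=|S|^{n-n/l}\geq|S|^{n/2}$ and $|K|=|Z||S|^{n/l}\leq m^2$. The subgroup $M=N_G(K)$ is determined by $K$, and for a given partition there are at most $|\Aut(S)|^{n-n/l}\leq m^2$ choices for $K$. So each partition contributes at most $m^2\cdot m^2\cdot m^{-5}\leq60^{-n/2}$. An invariant partition is determined by the block containing $S_1$, so there are at most $2^{n-1}$ of them. Altogether they contribute at most $2^{n-1}60^{-n/2}\leq1/30$. The lemma follows.
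\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $H$ is hypercentral, Proposition \ref{gen} follows from Lemma \ref{nil}. Otherwise there is a solution lying in no member of $\mathcal M$. This was shown in the previous subsection when $V$ is abelian, and it follows from Lemmas \ref{good} and \ref{bad} when $V$ is not. Such a solution generates $G$. This completes the induction and proves Proposition \ref{gen}, which contains the theorem.
\end{proof}

\end{document}
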